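\documentclass[10pt]{amsart}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm*}{\thistheoremname}
\newenvironment{namedtheorem*}[1]
 {\renewcommand{\thistheoremname}{#1}\begin{genericthm*}}{\end{genericthm*}}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{theo}[lemm]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Wandering intervals for maps with asymmetric critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a multimodal map with non-flat critical points has no wandering intervals if only one turning point is allowed to be asymmetric, and that two asymmetric turning points of any prescribed orders can produce one. We also find Denjoy counterexamples in the family $x\mapsto x^\ell+t \bmod 1$.
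\end{abstract}

\maketitle

\section{Introduction}

To what extent is a map of the interval or the circle determined by the order in which its orbits are arranged? Once periodic attractors are set aside, what can prevent two maps with the same combinatorics from being conjugate is the presence of wandering intervals.

Denjoy \cite{De} excluded such intervals for $C^2$ circle diffeomorphisms, and the argument of Schwartz \cite{Sc} applies to orbits that stay away from critical points. Non-flat critical points were dealt with in stages: by Guckenheimer \cite{Gu} and de Melo and van Strien \cite{MS89} for unimodal maps, by Yoccoz \cite{Yo} for circle homeomorphisms, by Blokh and Lyubich \cite{Ly,BL} for turning points, and by Martens, de Melo and van Strien \cite{MMS} and van Strien and Vargas \cite{SV} in general. Flat critical points do allow wandering intervals \cite{Ha,Me,Pa}.

These theorems require the same order on both sides of each critical point. Blokh asked whether this is necessary for unimodal maps; see \cite[Chapter IV]{MS}. Cui and Ding \cite{CD} treated asymmetric multimodal maps with negative Schwarzian derivative under summability conditions on the critical orbits. Kozlovski and van Strien \cite{KS} treated period doubling maps with one order equal to one. Olivares-Vinales and Shen \cite{OS} then proved that no asymmetric unimodal map has a wandering interval. Here we determine how far their theorem extends to several turning points.

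Let $\mathcal M$ be the class of continuous maps $f\colon[0,1]\to[0,1]$ that are $C^2$ with $f'\ne0$ outside a finite set of \emph{critical points} in $(0,1)$, each of one of the following kinds.
\begin{itemize}
\item A \emph{turning point} $c$ is a local extremum with \emph{orders} $\ell_-,\ell_+\ge1$. This means, as in \cite{OS}, that $|\varphi_\pm\circ f|=|\phi_\pm|^{\ell_\pm}$ on the two sides of $c$, for $C^2$ diffeomorphisms with $\phi_\pm(c)=\varphi_\pm(f(c))=0$. It is \emph{symmetric} if $\ell_-=\ell_+$, and \emph{asymmetric} otherwise.
\item A \emph{non-flat inflection point} $c$ is a point near which $f$ is monotone and $|f-f(c)|=|\phi|^\ell$, where $\phi$ is a $C^2$ diffeomorphism and $\ell>1$.
\end{itemize}

\begin{namedtheorem*}{Main Theorem}
\begin{enumerate}
\item Let $f\in\mathcal M$. If all turning points of $f$, with at most one exception, are symmetric of order greater than one, then $f$ has no wandering interval.
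\item Let $(\ell_j^-,\ell_j^+)$, $1\le j\le d$, be pairs of numbers in $[1,\infty)$, at least two of which have unequal entries. Then some $f\in\mathcal M$ with exactly $d$ critical points, all turning and with these orders, has a wandering interval. The map is $C^\infty$ off its turning points, and equals $f(c_j)\pm|x-c_j|^{\ell_j^\pm}$ on the two sides of the $j$th one.
\end{enumerate}
\end{namedtheorem*}

Here a non-degenerate interval is \emph{wandering} if its forward images are pairwise disjoint and none of its points is asymptotic to a periodic orbit. Part (1) contains the theorem of \cite{OS}. Together, the two parts give the exact threshold.

\begin{coro}
Prescribe the orders of the turning points, none of the pairs being $(1,1)$. Some map in $\mathcal M$ with these orders has a wandering interval if and only if at least two of the turning points are asymmetric. For every finite $r$ there is a $C^r$ bimodal map with a wandering interval whose two critical points have finite orders on both sides.
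\end{coro}

Kozlovski and van Strien \cite{KS} also raised the question whether a circle homeomorphism with an asymmetric critical point can have a wandering interval. It can.

\begin{theo}\label{th:circle}
For every $\ell>1$ there is $t$ such that the circle homeomorphism $x\mapsto x^\ell+t \pmod 1$, $0\le x<1$, has irrational rotation number and a wandering interval.
\end{theo}

This critical point is an inflection point of orders $(1,\ell)$. It follows (see \S\ref{sec:circle}) that the exceptional point in part (1) cannot be an arbitrary asymmetric inflection point. We do not settle the case of a single asymmetric inflection point with both orders greater than one, nor that of one asymmetric turning point accompanied by corners of orders $(1,1)$.

The proof of part (1) follows the plan of \cite{OS}. Lemmas A and C below are multimodal versions of the lemmas so named there, and Lemma B takes the place of their main estimate. Chains of pull-backs are used as in \cite{Ly,BL,MMS}. In part (2), expansion near a periodic point is compensated by passages near critical points, an idea used for surface diffeomorphisms by Colli and Vargas \cite{CV}. Theorem \ref{th:circle} is proved by passing through rational rotation numbers, as in Hall's construction \cite{Ha}. Palmisano \cite{Pa} used that scheme to obtain an example with a one-sided flat critical point.

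\section{Proof of the Main Theorem}

We reduce the theorem to four lemmas, which are proved in the next section. The letter $C$ denotes constants that may change from line to line, and $a\asymp b$ means $C^{-1}\le a/b\le C$.

\subsection{At most one asymmetric turning point}\label{sec:one}

Let $f$ be as in part (1), and suppose that $J$ is a wandering interval. Call an interval $I$ \emph{summable} if $\sum_n|f^n(I)|<\infty$. A summable interval $I\supset J$ has pairwise disjoint iterates: if $f^a(I)$ met $f^{a+b}(I)$, the intervals $f^{a+ib}(I)$ would converge to a periodic point as $i\to\infty$. So the union of all summable intervals containing $J$ has pairwise disjoint iterates, and is summable. Replacing $J$ by this union, we may assume that
\begin{equation}\label{eq:max}
\text{no neighborhood of $\overline J$ is summable.}
\end{equation}
All points of $J$ have the same limit set $\omega(J)$. It misses the interior of every $f^n(J)$, and is therefore nowhere dense.

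We use the following classical theorem \cite{MMS,SV}. A map in $\mathcal M$ has no wandering interval if near each critical point $|f-f(c)|=|\phi|^\ell$, with $\phi$ a $C^2$ diffeomorphism and $\ell>1$. If $\omega(J)$ contained no turning point, we could make all turning points quadratic without changing the orbit of a high iterate of $J$, contrary to this theorem. So $\omega(J)$ contains a turning point $c$, which we take to be the exceptional one if possible. All other critical points in $\omega(J)$ are then symmetric of order greater than one.

Extend $f$ slightly beyond $[0,1]$. Cover $\omega(J)$ by a union $\Omega$ of finitely many small open intervals with disjoint closures, such that the critical points in $\overline\Omega$ belong to $\omega(J)$ and lie in different components. Let $\Omega_e$ be the component containing a critical point $e$. If $e$ is a turning point, we choose $\Omega_e$ invariant under the local involution $\tau_e\ne\mathrm{id}$ defined by $f\circ\tau_e=f$. Write $\tau=\tau_c$.

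Let $Q$ be the interior of a high iterate of $J$, and let $Q_n=f^n(Q)$. We may assume that no $\overline{Q_n}$ contains a critical point, and that all $Q_n$ lie in $\Omega$ at distance at least $2\delta_0>0$ from $\partial\Omega$. On $\Omega_c$ put $\pi(x)=|f(x)-f(c)|$. The intervals $\pi(Q_n)$, for $Q_n\subset\Omega_c$, are pairwise disjoint.

\begin{defi}
The \emph{closest return times} $s_0<s_1<\cdots$ are the times $n$ at which $Q_n\subset\Omega_c$ and $\pi(Q_n)$ is closer to $0$ than at all earlier such times. We put
\[U_k=Q_{s_k},\qquad \pi(U_k)=(\beta_k,\alpha_k),\qquad \eta_k=\beta_k/\alpha_k,\]
and denote by $\ell_k$ the order of $c$ on the side containing $U_k$.
\end{defi}

Thus $\alpha_{k+1}\le\beta_k$ and $\alpha_k\to0$.

\begin{namedtheorem*}{Lemma A}
We have $\eta_k\to0$.
\end{namedtheorem*}

\begin{namedtheorem*}{Lemma B}
There is $\gamma>0$ such that $|U_{k+1}|\ge\eta_k^{-\gamma}\alpha_k$ for all large $k$.
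\end{namedtheorem*}

\begin{namedtheorem*}{Lemma C}
We have $\eta_{k+1}\le C\eta_k^{\ell_{k+1}}$ for all large $k$.
\end{namedtheorem*}

\begin{proof}[Completion of proof of part (1)]
Put $A_k=-\log\alpha_k$ and $G_k=-\log\eta_k$. Since $|U_{k+1}|\le C\alpha_{k+1}^{1/\ell_{k+1}}$, Lemmas B and C give
\[A_{k+1}\le\ell_{k+1}(A_k-\gamma G_k)+C,\qquad G_{k+1}\ge\ell_{k+1}G_k-C.\]
As $A_{k+1}>A_k$ and $G_k\to\infty$, the first inequality forces $\ell_k>1$ for large $k$. So $\Pi_k=\ell_{k_0+1}\cdots\ell_k$ grows geometrically. If $k_0$ is large, the second inequality gives $G_k\ge\Pi_k$ for all $k\ge k_0$. Hence
\[A_{k+1}/\Pi_{k+1}\le A_k/\Pi_k-\gamma+C/\Pi_{k+1}.\]
This is impossible, since $A_k>0$.
\end{proof}

\subsection{Two asymmetric turning points}\label{sec:two}

Let $\mu=d+1$. Let $f_*$ be the continuous map that fixes $0$ and maps each interval $[j/\mu,(j+1)/\mu]$ affinely onto $[0,1]$. Assign the given pairs of orders to its turning points, and let $c_1,c_2$ now denote two that receive unequal orders, say $m_i<\ell_i$.

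Let $p$ be the fixed point in the second lap, where the slope is $-\mu$. Let $\xi=c_2/\mu$, so that $f_*(\xi)=c_2$. Pulling back repeatedly through the second lap, we obtain preimages of $p/\mu$, of $c_1$ and of $\xi$ converging to $p$. Using the first and last laps, we obtain preimages of $p$ converging to $0$ and to $1$, whose orbits stay away from $\xi$ and from the turning points.

We modify $f_*$ in small neighborhoods of $\xi$ and of the turning points, disjoint from all these preimages and their connecting orbits. The new map is smooth with nonzero derivative off the turning points, and has the following properties.
\begin{itemize}
\item Near each turning point it has the form stated in part (2). The critical values $v_1^0,v_2^0$ of $c_1,c_2$ are among the above preimages of $p$.
\item On a fixed neighborhood of $\xi$ it is $x\mapsto c_2+e^{-L_0}(x-\xi)$, where $L_0$ will be large.
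\end{itemize}
Adding small multiples of bump functions equal to $1$ near $c_1$ and $c_2$, we obtain a family $f_v$, where $v=(v_1,v_2)$ is the pair of critical values.

Let $x_i=\pm(x-c_i)$ be the coordinate that is positive on the side of order $\ell_i$. Near $c_i$, for a sign $\sigma_i$,
\[f_v=v_i+\sigma_ix_i^{\ell_i}\quad(x_i\ge0),\qquad f_v=v_i+\sigma_i|x_i|^{m_i}\quad(x_i\le0).\]
Let $y$ be an affine coordinate centered at $p$ in which $[-1,1]$ is a very small interval. Write $\D_r=\{\zeta\in\mathbb C:|\zeta|<r\}$ and $\D=\D_1$. The construction provides the following affine inverse branches of iterates of $f_v$, all independent of $v$:
\begin{itemize}
\item $S(y)=-y/\mu$, and a map $H\colon\D\to\D$ with $H(0)\ne0$;
\item maps $\Psi_i^0$ of $y\in\D$ with $\Psi_i^0(0)=v_i^0$;
\item a map $\Gamma_1$ from a fixed disc about $x_1=0$ into $\{y\in\D\}$;
\item a map $\Gamma_2$ from a disc about $x_2=0$ of radius $\asymp e^{-L_0}$ into $\{y\in\D\}$, with $|\Gamma_2'|\asymp e^{L_0}$.
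\end{itemize}
No constant below depends on $L_0$.

We shall select $v$ by successive holomorphic reparametrizations. Let $v\colon\D^2\to\mathbb C^2$ be holomorphic, and suppose that it sends real points to parameters of our family. A \emph{branch} is a holomorphic function $\phi(z,\zeta)$ on $\D^2\times\D_r$ with the following properties. It is real at real points, $|\phi|\le2$, and $\phi':=\partial_\zeta\phi$ never vanishes. For real $z$, the restriction of $\phi(z,\cdot)$ to $(-r,r)$ is a right inverse of a fixed iterate of $f_{v(z)}$, read in specified coordinates. We often omit $z$.

\begin{defi}
A \emph{chart} at $c_i$ is a branch $\Psi_i$ from $y\in\D$ to the original coordinate such that $\Psi_i(z,z_i)=v_i(z)$. Its \emph{size} is $E_i=-\log|\Psi_i'(0,0)|$. A \emph{configuration} is a map $v$ with a chart at each of $c_1,c_2$.

A \emph{channel} to $c_i$ of \emph{depth} $\lambda$ is a branch $\Gamma$ from $x_i\in\D_{e^{-\lambda}}$ into $\{y\in\D\}$. Its \emph{defect} is $\Delta=\lambda-\log|\Gamma'(0,0)|$.

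The \emph{interval at $c_i$} of \emph{level} $u$ and \emph{width} $w$ is $\{e^{-u-w}\le x_i\le e^{-u}\}$.
\end{defi}

So a channel contracts an interval of length about $e^{-\Delta}$ onto the $e^{-\lambda}$-neighborhood of $c_i$. A \emph{refinement} of a configuration is a configuration whose parameter map is $v\circ\Theta$, where $\Theta\colon\D^2\to\D^2$ is holomorphic and real at real points. Old branches pass to the refinement by substitution.

Given $\theta,\delta>0$, consider a configuration with a channel to $c_2$ of depth $L$ and defect $\Delta$, and an interval $U$ at $c_1$ of level $u$ and width $w$. We call these data \emph{$L$-admissible} if
\[\Delta,w\le\delta L,\qquad \tfrac12\theta L\le u\le2\theta L,\qquad E_1\le m_1u+\delta L,\qquad E_2\le(\ell_2+\delta)L.\]

\begin{namedtheorem*}{Lemma D}
There are $\theta,\delta>0$ such that the following holds for all large $L$. Any $L$-admissible data have a refinement, with $\Theta(\D^2)\subset\D_{1/L}^2$, carrying $L'$-admissible data for some $L'\ge2L$. For each real parameter of the refinement, an iterate of $f_v$ maps $U$ homeomorphically into the new interval $U'$.
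\end{namedtheorem*}

\begin{proof}[Completion of proof of part (2)]
Start with $v_i(z)=\Psi_i^0(z_i)$, the charts $\Psi_i^0$ and the channel $\Gamma_2$, whose depth is $L=L_0+O(1)$. Let $U$ be the interval at $c_1$ of level $\theta L$ and width $1$. Since $E_1,E_2,\Delta=O(1)$, these data are $L$-admissible when $L_0$ is large. Apply Lemma D repeatedly. Each set of real parameters lies in a compact subset of the preceding one, so they have a common point $v$.

All iterates of $f_v$ are injective on $U$, and $c_1\in\omega(x)$ for every $x\in U$. At each stage the chart shows that the orbit of $c_1$ contains a point with $|y|\le1/L$. Hence $\omega(x)$ also contains the fixed point $p$, and is not a periodic orbit. An open interval on which all iterates are monotone is either wandering or consists of points asymptotic to periodic orbits \cite[Lemma II.3.1]{MS}. So the interior of $U$ is wandering.
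\end{proof}

\section{Proof of Lemmas}

Until \S\ref{sec:D} we are in the setting of \S\ref{sec:one}.

\subsection{Cross-ratio distortion along chains}

Let $T$ be an open interval containing the closure of an interval $P$. We call the components $X_1,X_2$ of $T\setminus P$ the \emph{sides} of $P$, and put
\[h(T,P)=\log\Bigl(1+\frac{|P|}{|X_1|}\Bigr)+\log\Bigl(1+\frac{|P|}{|X_2|}\Bigr).\]
This is the logarithm of a cross-ratio. The map $x\mapsto x^\ell$ on $(0,\infty)$, $\ell\ge1$, has non-positive Schwarzian derivative, so it does not decrease $h$. A fixed $C^2$ diffeomorphism changes $h$ by $O(|T|)$. Hence
\begin{equation}\label{eq:cr}
h(T,P)\le h(f(T),f(P))+C|T|\quad\text{if $T\subset\Omega$ contains no critical point.}
\end{equation}
Let $N_\e(P)$ be the open interval obtained by adding $\e|P|$ to each side of $P$. If $e\ne c$ is a critical point of order $\ell$, then $|f'(x)|\asymp|x-e|^{\ell-1}$ on $\Omega_e$. So for $P\subset\Omega_e\setminus\{e\}$,
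\begin{equation}\label{eq:sym}
|f(P)|\ge|P|^\ell/C,\qquad |f'|\le C|f(P)|/|P|\ \text{ on }N_1(P)\cap\Omega_e.
\end{equation}

Let $P_j=f^j(P_0)\subset\Omega$ for $0\le j\le n$, and let $T^n\subset\Omega$ be an open interval containing $\overline{P_n}$. Its \emph{chain} is defined by letting $T^j$ be the component of $\Omega\cap f^{-1}(T^{j+1})$ that contains $P_j$. If $j<n$ and $T^j$ contains a turning point $e$, then $T^j$ is $\tau_e$-invariant.

\begin{lemm}\label{lem:chain}
Suppose that no point lies in more than four of the $T^j$, and that the $P_j$ are at distance at least $\delta_0$ from $\partial\Omega$. Suppose also that for $j<n$ we have $c\notin T^j$ and $\overline{P_j}$ contains no critical point. Then $h(T^0,P_0)\le h(T^n,P_n)+C$.
\end{lemm}

\begin{proof}
Put $h_j=h(T^j,P_j)$. Suppose first that $T^j$ contains no critical point. Each side of $P_{j+1}$ in $f(T^j)$ is either a full side in $T^{j+1}$, or the image of an interval of length at least $\delta_0$. In the latter case it contributes $O(|P_{j+1}|)$ to $h$. So \eqref{eq:cr} gives $h_j\le h_{j+1}+C|T^j|$.

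Now let $T^j$ contain a critical point $e$, and let $X$ be a side of $P_j$. Its contribution to $h_j$ is bounded if $|X|\ge|P_j|$ or if $X$ reaches $\partial\Omega$. It is also bounded if $e\in X$ is a turning point, since then $X\supset\tau_e(P_j)$ and $e$ is symmetric. In the remaining case $f$ maps $X$ onto a side $X'$ of $P_{j+1}$, and $|P_j|/|X|\le C|P_{j+1}|/|X'|$ by \eqref{eq:sym}. Two such sides have different images. So $h_j\le h_{j+1}+C$.

There are boundedly many steps of the second kind, and $\sum|T^j|\le4|\Omega|$.
\end{proof}

\begin{lemm}\label{lem:der}
There are $C,\sigma>0$ with the following property. Let $P_0$ be one of the $Q_i$, and let $T^0,\dots,T^n$ be a chain of pairwise disjoint intervals, with $c\notin T^j$ for $j<n$. Suppose that $h(T^n,P_n)\le\log K$, where $K\ge2$. Then $N=N_{K^{-C}}(P_0)\subset T^0$, and
\[|Df^n|\le K^C|P_n|/|P_0|\quad\text{on }N.\]
If an interval $B\subset N$ contains a critical point of $f^n$, then on $B$ this bound can be multiplied by $(|B|/|P_0|)^\sigma$.
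\end{lemm}

\begin{proof}
By Lemma \ref{lem:chain}, there is $\e\asymp1/K$ such that $N_{2\e}(P_j)\subset T^j$ and $\e|P_j|\le\delta_0$ for all $j$. Cut the chain into boundedly many blocks: single steps at which $T^j$ contains a critical point, and runs without critical points. It suffices to prove the first bound for each block, because it implies that the block maps $N_{\e'}$ into $N_{K^C\e'}$. For a single step the bound is \eqref{eq:sym}.

Consider a run $g=f^{j'-j}$. Apply Lemma \ref{lem:chain} to $N_\e(P_i)$ for each $j<i\le j'$. We find that the orbit of any $x\in N_{K^{-C}}(P_j)$ stays in these neighborhoods during the run. Let $P'$ be the interval between $x$ and the farther endpoint of $P_j$. Then $|P'|\ge|P_j|/2$ and $|g(P')|\le2|P_{j'}|$. Apply Lemma \ref{lem:chain} to $P'$ and to the neighborhood of $g(P')$ with a side of length $\rho$ at $g(x)$ and another of length $\e|P_{j'}|$. Letting $\rho\to0$, we get $|Dg(x)|\,|P'|\le CK|g(P')|$, as required.

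Finally, suppose that $f^j(B)$ contains a critical point of order $\ell$, with $j<n$. We know that $|f^j(B)|\le K^C|B||P_j|/|P_0|$. So on $f^j(B)$, by \eqref{eq:sym},
\[|f'|\le C|f^j(B)|^{\ell-1}\le K^C(|B|/|P_0|)^{\ell-1}|P_{j+1}|/|P_j|.\]
Since $\ell>1$, this gives the extra factor.
\end{proof}

\subsection{Proof of Lemma A}

Fix $k\ge1$, and put $s=s_k$ and $t=s_k-s_{k-1}$. Let $T=T_k$ be the component of $\{\beta_{k+1}<\pi<\alpha_{k-1}\}$ that contains $U_k$. Let $T^0,\dots,T^s=T$ be its chain along $Q_0,\dots,Q_s$. Any $Q_n$ that meets $T$ is contained in $T$, and for $n\le s$ this can happen only if $n=s$ or $n=s-t$.

\begin{lemm}\label{lem:mult}
No $\overline{T^j}$ contains $c$, and no point lies in more than four of the $T^j$.
\end{lemm}

\begin{proof}
Since $c\in\omega(J)$, every compact forward invariant set containing some $Q_n$ contains $c$. Suppose that $j$ is the largest index with $c\in\overline{T^j}$. Then $j<s$ and $\sup\pi(Q_j)\ge\alpha_{k-1}$, so $f(T)\subset f(T^j)\subset T^{j+1}$. Thus $\overline{T^{j+1}}\cup\dots\cup\overline{T^s}$ is forward invariant and omits $c$, a contradiction. This proves the first assertion. The same reasoning now gives
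\begin{equation}\label{eq:notrap}
f(T^{j'})\not\subset T^{j+1}\qquad(0\le j<j'\le s).
\end{equation}

Next, \emph{a turning point $e$ lies in at most two of the $T^j$}. Indeed, if $e\in T^j\cap T^{j'}$ with $j<j'$, both intervals are $\tau_e$-invariant, hence nested. By \eqref{eq:notrap}, $T^j\subset T^{j'}$. So $Q_{s-(j'-j)}\subset T$, and $j'-j=t$.

Let $\mathcal D$ be the set of $n\in[1,s]$ such that $T^{s-n}$ meets $T\cup\tau(T)$. If $T^j$ meets $T^{j'}$ and $j<j'$, then $j'-j\in\mathcal D$. So it suffices to show that $\#\mathcal D\le3$.

Let $n\in\mathcal D$. Since $T^{s-n}$ contains $Q_{s-n}$, it meets $U_{k-1}$ or $\tau(U_{k-1})$. Then $Q_{s-t+n}$ meets $T$, so it lies in $T$. It follows that $n\ge t$, and that $T^{s-n}$ contains $U_{k-1}$ or $\tau(U_{k-1})$. Hence $T^{s-n+t}\supset U_k$, and either $n=t$ or $n-t\in\mathcal D$. Therefore $\mathcal D=\{t,2t,\dots,rt\}$ for some $r\ge0$.

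Suppose that $r\ge4$. Let $U^*$ be whichever of $U_{k-1},\tau(U_{k-1})$ lies in $T$, and let $X$ be the convex hull of $U^*\cup U_k$. By the preceding paragraph,
\[X\subset T^{s-it}\qquad(i=1,2,3).\]
If $f^u(X)$ contained a turning point for some $0\le u<t$, that point would lie in three of the $T^j$. So $f^t$ is monotone on $X$. It maps $U^*$ to $U_k$, and $U_k$ to $Q_{s+t}\subset T$.

If $Q_{s+t}\subset X$, then $f^t(X)\subset X$ and the closure of the orbit of $X$ omits $c$, which is impossible. So $Q_{s+t}$ is closer to $c$ than $U_k$, and $t':=s_{k+1}-s\le t$. From $T^{s-2t}\supset U_k$ we get $T^{s-2t+t'}\supset U_{k+1}$. Thus $2t-t'\in\mathcal D$, which forces $t'=t$. But then $T^{s-t}$ contains $X$ and $U_{k+1}=Q_{s+t}$, hence all of $T$. This contradicts \eqref{eq:notrap}.
\end{proof}

\begin{proof}[Proof of Lemma A]
We claim that $h(T_k,U_k)\to\infty$. Otherwise, by Lemmas \ref{lem:chain} and \ref{lem:mult}, a fixed neighborhood $I$ of $\overline Q$ lies in $T_k^0$ for infinitely many $k$. Then $\sum_j|f^j(I)|\le4|\Omega|$, contrary to \eqref{eq:max}.

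Put $d_k=\alpha_k-\beta_k$. By \eqref{eq:cr},
\[\log\Bigl(1+\frac{d_k}{\alpha_{k-1}-\alpha_k}\Bigr)+\log\Bigl(1+\frac{d_k}{\beta_k-\beta_{k+1}}\Bigr)\to\infty.\]
The denominators are at least $d_{k-1}$ and $d_{k+1}$, respectively. So for large $k$, the inequality $d_k\le d_{k-1}$ implies $d_{k+1}\le d_k$. As $d_k\to0$, the sequence is eventually non-increasing. The first term above is then bounded, and therefore
\[d_{k+1}\le\beta_k-\beta_{k+1}=o(d_k).\]
Summing over the indices from $k$ on gives $\beta_k=o(d_k)$.
\end{proof}

\subsection{Proof of Lemmas B and C}

Fix a large $k$, and put
\[t=s_{k+1}-s_k,\qquad F=f^t,\qquad V=\{x\in\Omega_c:\pi(x)<\alpha_k\}.\]
Let $V^j$, $s_k<j\le s_{k+1}$, be the chain of $V$ along the $Q_j$.

\begin{lemm}\label{lem:V}
The intervals $V^j$ are pairwise disjoint. If $f(c)\in V^{s_k+1}$, then $c\in F(V)$.
\end{lemm}

\begin{proof}
If two of them meet, then some $V^j$ with $s_k<j<s_{k+1}$ meets $V$. Since it contains $Q_j$, it meets $U_k$ or $\tau(U_k)$. So $Q_{s_k+s_{k+1}-j}$ meets $V$ at a time strictly between $s_k$ and $s_{k+1}$, which is impossible.

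If $f(c)\in V^{s_k+1}$, then $f(V)\subset V^{s_k+1}$. So the compact set $f(\overline V)\cup\dots\cup f^t(\overline V)$ is forward invariant, and it must contain $c$. The first $t-1$ of these sets omit $c$, and $F(\partial V)$ is an endpoint of $U_{k+1}$. Hence $c\in F(V)$.
\end{proof}

\begin{proof}[Proof of Lemma C]
Let $V'$ be the component of $V\setminus\{c\}$ containing $U_{k+1}$, and let $I\supset f(U_k)$ be the first interval of its chain. If $f(c)\in I$, then $F(V)\subset V'$, contrary to Lemma \ref{lem:V}. So $h(I,f(U_k))\ge\log(1/\eta_k)$.

By Lemma A, the side of $U_{k+1}$ away from $c$ is longer than $U_{k+1}$. Hence
\[h(V',U_{k+1})\le\ell_{k+1}^{-1}\log(1/\eta_{k+1})+C.\]
Lemma \ref{lem:chain} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma B]
Write $\eta=\eta_k$, $\alpha=\alpha_k$ and $K=\eta^{-\gamma}$, and suppose that $|U_{k+1}|<K\alpha$. The exponents $C$ below do not depend on $\gamma$. So if $\gamma$ is small, then $K^C$ times any of the fixed positive powers of $\eta$ that occur tends to $0$ as $k\to\infty$. We shall show that $Q$ is attracted to a periodic orbit.

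Both components of $V\setminus\{c\}$ have length at least $\alpha/C$, so $h(V,U_{k+1})\le2\log K$. Put
\[M=f^{t-1},\qquad B=\{w:|w-f(c)|\le\eta^{1/2}\alpha\},\qquad W=\{x:|x-c|\le\eta^{2/3}\alpha\}.\]
Then $f(W)\subset B\subset N_{4\eta^{1/2}}(f(U_k))$. By Lemma \ref{lem:der}, $B\subset V^{s_k+1}$ and
\begin{equation}\label{eq:DM}
|DM|\le K^C|U_{k+1}|/\alpha\le K^{C+1}\quad\text{on }B.
\end{equation}
By Lemma \ref{lem:V}, $c\in F(V)$. Since $c\notin U_{k+1}$, we have $c\in F(\{\pi\le\beta_k\})$. Therefore
\begin{equation}\label{eq:Fc}
|F(c)-c|\le K^C\eta\alpha.
\end{equation}

\noindent\textbf{Case 1.} \emph{Either $\ell_{k+1}=1$, or $M$ has a critical point in $B$.}
In the first situation $|U_{k+1}|\le C\alpha_{k+1}\le C\eta\alpha$, so $|DM|\le K^C\eta$ on $B$. In the second, Lemma \ref{lem:der} gives $|DM|\le K^C\eta^{\sigma/2}$ on $B$. Either way $|DF|\le1/2$ on $W\setminus\{c\}$, and by \eqref{eq:Fc} $F$ contracts $W$ into itself. Since some $Q_n$ lies in $W$, this is a contradiction.

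\smallskip
\noindent\textbf{Case 2.} \emph{$\ell_{k+1}>1$, and $M$ has no critical point in $B$.}
Say that $U_{k+1}$ is to the right of $c$. Now $M$ is monotone on $f(V)$, so $c$ is the only turning point of $F|V$. The interval $F(V)$ contains $c$, and its endpoints are $F(c)$ and an endpoint of $U_{k+1}$. Thus $F(c)\le c$, and $c$ is a minimum of $F$.

Suppose that $F(c)<c$ and $F^2(c)\le c$. Then $F$ maps $[F(c),c]$ monotonically into itself, and sends a neighborhood of $c$ into this interval. So $Q$ is attracted to a periodic orbit.

Otherwise $F(c)=c$ or $F^2(c)>c$. Let $Y=[c,c+\eta^{3/4}\alpha]$. By \eqref{eq:DM} and \eqref{eq:Fc}, $F(Y)\subset W$. On $Y$ we have $|f'|\le C\eta^{3(\ell_{k+1}-1)/4}$, so $|DF|\le1/2$ and $F^2$ is $\frac12$-Lipschitz there. If $F(c)=c$, then $F$ contracts $Y$ into itself. If $\rho:=F^2(c)-c>0$, then $\rho\le K^C\eta\alpha$, and $F^2$ contracts $[c,c+2\rho]\subset Y$ into itself. In both situations the invariant interval contains some $Q_n$ or $\tau(Q_n)$, a contradiction.
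\end{proof}

\subsection{Proof of Lemma D}\label{sec:D}

We return to the setting of \S\ref{sec:two}. We write $a\approx b$ if $|a-b|\le C\log L$, and $a\lesssim b$ if $a\le b+C\log L$. The proof uses a bounded number of operations, and all sizes, depths, defects, levels and widths in it are $O(L)$. In each lemma, existing branches are kept, and quantities that are not mentioned change by $O(\log L)$.

A \emph{port} at $c_i$ of depth $\nu$ is a branch $\Xi$ from $y\in\D$ to the coordinate $x_i$ such that
\[|\Xi+e^{-\nu}|\le e^{-\nu}/10,\qquad -\log|\Xi'(0,0)|\approx\nu.\]
It leads orbits from the side of lower order back to $p$.

To \emph{wait} $n$ steps at $c_i$ is to substitute $S^n(z_i)$ for $z_i$ and to replace $\Psi_i$ by $\Psi_i\circ S^n$. This is a refinement, and it adds $n\log\mu$ to $E_i$.

Call a branch \emph{straight} if $\phi'=\phi'(0,0)(1+O(1/L))$ on its whole domain. Let $\phi$ be a branch on $\D^2\times\D_r$ with $r|\phi'(0,0)|\ge e^{-L^2}$. By Cauchy's estimate, $\log(\phi'/\phi'(0,0))$ has real part at most $2L^2$ for $|\zeta|\le r/2$. By the Borel--Carath\'eodory inequality, it is $O(1/L)$ for $|z_1|,|z_2|,|\zeta|/r\le L^{-3}$.

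We can therefore make all charts, channels and ports straight. We wait $n=\lceil3\log L/\log\mu\rceil$ steps at both points, compose the ports with $S^n$, and shrink the discs of the channels by the factor $L^{-3}$. This changes all our quantities by $O(\log L)$. We do it before each use of Lemmas \ref{lem:port} and \ref{lem:land}. In particular $\Theta(\D^2)\subset\D^2_{1/L}$ will hold.

\begin{lemm}\label{lem:port}
If $\nu\ge\sqrt L$ and $E_i\lesssim m_i\nu$, there is a refinement with $E_i\approx m_i\nu$ and a port at $c_i$ of depth $\approx\nu$.
\end{lemm}

\begin{proof}
Wait at $c_i$ until $E_i\approx m_i\nu$. Choose $j\in\{0,1\}$ so that $\sigma_i\Psi_i'(0,0)S^jH(0)>0$. For $y$ and $z_i$ in a small fixed disc, the quantity
\[\sigma_i\bigl(\Psi_i(S^jH(y))-v_i\bigr)=\sigma_i\Psi_i'(0,0)\bigl(S^jH(y)-z_i\bigr)(1+O(1/L))\]
is within five percent of that positive number. Let $\Xi(y)$ be minus its principal $m_i$th root. For real arguments, $f_v(\Xi(y))=\Psi_i(S^jH(y))$. After waiting a fixed number $n$ of steps, $\Xi\circ S^n$ is the required port.
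\end{proof}

The next lemma sends the orbit of $c_i$ through a channel and into a port. The case $i=j$ is allowed.

\begin{lemm}\label{lem:land}
Let $\Gamma$ be a channel to $c_j$ of depth $\lambda$ and defect $\Delta$, and let $\Xi$ be a port at $c_j$ of depth $\nu\ge\lambda+1$. Let $a\ge E_i+\Delta-\lambda$. Then there are a refinement with $E_i\approx a+\nu$, a constant $s\asymp e^{-a}$ with $s\le e^{-a}$, and a branch $M$ defined for $x=x_j\in\D_{e^{-\lambda}}$, such that
\begin{equation}\label{eq:M}
\sigma_iM'=s(1+O(1/L)),\qquad \sigma_i(M(x)-v_i)=s\,(x+\e(z))(1+O(1/L)),
\end{equation}
where $|\e(z)-e^{-\nu}|\le e^{-\nu}/10$.
\end{lemm}

\begin{proof}
Put $M=\Psi_i\circ S^n\circ\Gamma$ and $s=\mu^{-n}e^{-E_i+\lambda-\Delta}$. Choose $n\ge1$ so that $s$ has the required size and $\sigma_iM'(0,0)>0$. This is possible because $S$ reverses orientation. Introduce a new variable $z_i'\in\D$, and consider the equation
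\[z_i=S^n\,\Gamma\bigl(z,\Xi(z,z_i')\bigr).\]
The right side has modulus at most $1/\mu$. By Rouch\'e's theorem there is exactly one solution $z_i\in\D$, and it is simple. So it is holomorphic in $z_i'$ and the other parameter, and real when they are real. Substituting it defines $\Theta$.

Now $v_i=\Psi_i(z_i)=M(\Xi(z_i'))$. So $M\circ\Xi$ is a chart, of size $\approx a+\nu$, and \eqref{eq:M} holds with $\e=-\Xi(z_i')$.
\end{proof}

Write $m=m_2$ and $\ell=\ell_2$. Because $m<\ell$, a channel to $c_2$ can be deepened by a definite factor at almost no cost in its defect.

\begin{lemm}\label{lem:deep}
Suppose that there is a channel to $c_2$ of depth $\lambda\ge L$ and defect $\Delta$. Let $t\ge0$ and $\lambda'=(\ell\lambda-\Delta)/m-t$. Assume that $\lambda'\ge\lambda+\sqrt L$ and $E_2\lesssim m\lambda'$. Then some refinement has a channel to $c_2$ of depth $\approx\lambda'$ and defect $\approx\Delta$, a port at $c_2$ of depth $\approx\lambda'+t$, and
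\[E_2\approx(\ell-1)\lambda+\lambda'.\]
\end{lemm}

\begin{proof}
Use Lemma \ref{lem:port} to make ports of depths $\nu\approx\lambda'$ and $\approx\lambda'+t$, in this order. Then $E_2\approx\ell\lambda-\Delta$. With the current values of $E_2,\lambda,\Delta$, apply Lemma \ref{lem:land} to the first port, with $i=j=2$ and
\[a=\max\{E_2+\Delta-\lambda,\ (\ell-1)\lambda+\log L\}\approx(\ell-1)\lambda.\]
This gives the stated value of $E_2$. Put $\e_0=e^{-\nu}$, $\rho=s^{1/(\ell-1)}$ and $K=4^{1/(\ell-1)}$. Then $-\log\rho\approx\lambda$, $K\rho<e^{-\lambda}$ and $\e_0=o(\rho)$. Define
\[g(x)=\bigl(\sigma_2(M(x)-v_2)\bigr)^{1/\ell},\qquad \Sigma=\{0<|x|<K\rho,\ |\arg x|<\pi/4\}.\]
For $x\in\Sigma\cup\D_{\e_0/10}$ we have $|\arg(x+\e(z))|<\pi/4$. By \eqref{eq:M},
\[|g(x)|\le(2Ks\rho)^{1/\ell}<K\rho,\qquad|\arg g(x)|\le\ell^{-1}\bigl(\pi/4+O(1/L)\bigr)<\pi/4.\]
So $g$ maps this set into $\Sigma$. For real arguments, $f_v(g(x))=M(x)$. Hence $\Gamma\circ g^r$ is a channel on $\D_{\e_0/10}$ for every $r\ge1$.

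At $z=0$, the points $\xi_n=g^n(0)$ increase, and $\xi_1\asymp\rho(\e_0/\rho)^{1/\ell}$ is much larger than $\e_0$. So $\xi_{n+1}/\rho\asymp(\xi_n/\rho)^{1/\ell}$ for $n\ge1$. It follows that $\xi_r\asymp\rho$ for some $r=O(\log L)$. Since $g'(\xi_n)\asymp\xi_{n+1}/(\xi_n+\e_0)$, the chain rule gives
\[\log(g^r)'(0)=\log(\rho/\e_0)+O(r).\]
The defect of $\Gamma\circ g^r$ is therefore $\approx-\log(\rho|\Gamma'(0,0)|)\approx\Delta$.
\end{proof}

\begin{lemm}\label{lem:move}
Let $U$ be an interval at $c_i$ of level $u\ge\sqrt L$ and width $w$. Suppose that $c_j$, $j\ne i$, has a channel of depth $\lambda$ and defect $\Delta$, and a port of depth $\nu$. Put $u'=\nu-\ell_iw$, and assume that
\[u'\ge\lambda+\sqrt L,\qquad E_i+\Delta-\lambda\lesssim\ell_iu-u'.\]
Then there are a refinement with $E_i\approx\ell_i(u+w)$ and an interval $U'$ at $c_j$ of level $\approx u'$ and width $\approx\ell_iw$ such that, for all real parameters, an iterate maps $U$ homeomorphically into $U'$.
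\end{lemm}

\begin{proof}
Apply Lemma \ref{lem:land} with $a=\max\{E_i+\Delta-\lambda,\ \ell_iu-u'+2\}\approx\ell_i(u+w)-\nu$. Put $x^*=2e^{-\ell_iu}/s$. Then $-\log x^*\approx u'$ and $e^{-\nu}<x^*<e^{-\lambda}$. By \eqref{eq:M},
\[\sigma_i(M(e^{-\nu})-v_i)\le3se^{-\nu}\le e^{-\ell_i(u+w)},\qquad\sigma_i(M(x^*)-v_i)\ge e^{-\ell_iu}.\]
So $M(U')\supset f_v(U)$ for $U'=[e^{-\nu},x^*]$.
\end{proof}

\begin{proof}[Proof of Lemma D]
Fix $1<\kappa<\ell/m$, and let $\theta=\frac12(\ell-1)(1-1/\kappa)$. The constants $C_1,C_2,C_3$ below depend only on $\kappa$ and the orders. We choose $\delta<1$ small, then an integer $N$ large, and finally $L$ large.

\smallskip
\noindent\textbf{Step 1: deepening the channel.}
Put $t=(\ell_1+1)\delta L$ and $b=(2\delta L+mt)/(\ell-1)$. Shrink the disc of the channel by the factor $e^{-b}$. Its depth and defect become $\lambda_0=L+b$ and $\Delta_0=\Delta+b$. Put
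\[W=\Delta_0+mt\le C_1\delta L,\qquad\lambda_{n+1}=(\ell\lambda_n-W)/m.\]
By the choice of $b$, we have $E_2\le(\ell+\delta)L\le m\lambda_1$. If $C_1\delta\le\min\{\ell-m\kappa,2\theta\}$, then $\lambda_{n+1}\ge\kappa\lambda_n$ and
\[(\ell-1)\lambda_n+\lambda_{n+1}\le(\ell-2\theta)\lambda_{n+1}\le m\lambda_{n+2}.\]
So Lemma \ref{lem:deep} can be applied $N$ times. We obtain a channel to $c_2$ of depth $\approx\lambda_N\ge\kappa^NL$ and defect $\approx\Delta_0$, a port at $c_2$ of depth $\approx\lambda_N+t$, and
\begin{equation}\label{eq:E2}
E_2\lesssim(\ell-2\theta)\lambda_N.
\end{equation}

\noindent\textbf{Step 2: from $c_1$ to $c_2$.}
Put $u_2=\lambda_N+t-\ell_1w$, which lies in $[\lambda_N+\delta L,\lambda_N+t]$. Since $m_1<\ell_1$, for small $\delta$ we have
\[\Delta_0+t\le\tfrac12(\ell_1-m_1)\theta L-\delta L\lesssim\ell_1u-E_1.\]
So Lemma \ref{lem:move} applies with $i=1$ and $j=2$. It carries $U$ into an interval at $c_2$ of level $\approx u_2$ and width $\approx\ell_1w$. Afterwards $E_1\approx\ell_1(u+w)\le C_2L$.

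\smallskip
\noindent\textbf{Step 3: from $c_2$ to $c_1$.}
Let $\nu=\theta\lambda_N+\ell\ell_1w$. If $\theta\kappa^N\ge C_2$, Lemma \ref{lem:port} gives a port at $c_1$ of depth $\approx\nu$, with $E_1\approx m_1\nu$. The channel $\Gamma_1$ has depth and defect $\approx0$. By \eqref{eq:E2}, $E_2\lesssim\ell u_2-\theta\lambda_N$. So Lemma \ref{lem:move} applies with $i=2$ and $j=1$. We obtain an interval $U'$ at $c_1$ of level $u'\approx\theta\lambda_N$ and width $\approx\ell\ell_1w$. Afterwards $E_2\approx\ell(\lambda_N+t)$.

\smallskip
Let $L'\approx\lambda_N$ be the present depth of the channel to $c_2$. Its defect, the width of $U'$, and the numbers $E_1-m_1u'$ and $E_2-\ell L'$ are all $\lesssim C_3\delta L$. If $\kappa^N\ge\max\{2C_3,3\}$ and $L$ is large, they are at most $\delta L'$, and $L'\ge2L$. So the new data are $L'$-admissible.
\end{proof}

\section{Proof of Theorem \ref{th:circle}}\label{sec:circle}

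We work with the lifts $f_t(x)=t+\lfloor x\rfloor+(x-\lfloor x\rfloor)^\ell$. They have negative Schwarzian derivative off $\mathbb Z$. Call $t$ \emph{good} if $0$ is periodic modulo $1$, with rotation number $p/q$ in lowest terms, and $F=f_t^q-p$ satisfies $F'(0^-)>1$. For example, $t=0$ is good.

For a good $t$, let $b$ be the smallest positive point of the lifted periodic orbit. Then $F(x)<x$ near both ends of $(0,b)$. Suppose that $F$ had a fixed point in $(0,b)$. At the largest one $F'\le1$, while $F'$ takes the value $1$ on each side of it. This contradicts the minimum principle for negative Schwarzian derivative \cite[Chapter II.6]{MS}. Hence $F(x)<x$ off the periodic orbit.

As $F(x)\asymp x^\ell$ for small $x>0$, the limit
\[B(x)=\lim_{j\to\infty}\ell^{-j}\log(1/F^j(x))\]
exists on $(0,b)$. It is positive, continuous and non-increasing, and $B\circ F=\ell B$. We say that $t$ \emph{captures} an open interval $J$ if, modulo $1$, some iterate of $\overline J$ is $[y_1,y_2]\subset(0,b)$ with $B(y_1)<\ell B(y_2)$. In that case $F(y_2)<y_1$, so the iterates of $J$ are pairwise disjoint modulo $1$.

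\begin{lemm}\label{lem:capture}
Let $t_0$ be good, with rotation number $p/q$, and let it capture $J$. Let $q'p-p'q=1$ with $0\le q'<q$. Then there are good parameters $t<t_0$ capturing $J$, arbitrarily close to $t_0$, with rotation number $(np+p')/(nq+q')$ and $n$ arbitrarily large.
\end{lemm}

\begin{proof}
Constants may depend on $t_0$. Put $F_t=f_t^q-p$, $G_t=f_t^{q'}-p'$ and $\Lambda=F_{t_0}'(0^-)$. The map $G_{t_0}$ sends the component of the complement of the periodic orbit just to the left of $0$ diffeomorphically onto $(0,b)$.

For $t<t_0$ we have $F_t<\mathrm{id}$. So for each $n\ge1$ there is a unique $t_n<t_0$ with $F_{t_n}^nG_{t_n}(0)=0$, and $t_n\to t_0$. Its rotation number is the stated fraction, which is in lowest terms. Take $t=t_n$, and put $\e=-F_t(0)\asymp t_0-t$ and $L_n=\log(1/\e)$.

Near $0$, the map $F_t$ is $f_0$ followed by a diffeomorphism that depends smoothly on $t$. So for a small fixed $\rho$,
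\begin{align*}
F_t'(x)&=\Lambda+O(|x|+\e)&&(-\rho\le x<0),\\
F_t(x)+\e\asymp x^\ell,\qquad F_t'(x)&=\ell\,(1+O(x^\ell))\,\frac{F_t(x)+\e}{x}&&(0<x\le\rho).
\end{align*}
By the first estimate, the orbit of $-\e$ reaches distance $\asymp\rho$ from $0$ after $L_n/\log\Lambda+O(1)$ iterates, with derivative $\asymp1/\e$. Then $G_t$ and boundedly many iterates of $F_t$ take it, with derivative $\asymp1$, to a point $\xi_0\in(0,\rho)$ bounded away from $0$.

Let $\xi_j=F_t^j(\xi_0)$. By the choice of $t$, we have $\xi_{r+1}=0$ for some $r$, and then $\xi_r\asymp\e^{1/\ell}$. For $j<r$ we have $\xi_{j+1}\asymp\xi_j^\ell$. Hence $\ell^r\asymp L_n$, and
\[(F_t^{r+1})'(\xi_0)\asymp\ell^r\prod_{j=0}^r\frac{\xi_{j+1}+\e}{\xi_j}\asymp\e L_n.\]
Counting iterates gives $L_n\sim n\log\Lambda$. Write $\widetilde F=F_t^nG_t=\widetilde M\circ f_0$. We have shown that $\widetilde M'(0)\asymp L_n$. In particular $t_n$ is good for large $n$.

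The neighbors of $0$ in the new periodic orbit are $-\e$ and $\xi_r$. So $\widetilde M$ maps a neighborhood of $0$ diffeomorphically onto $(-\e,\xi_r)$, with negative Schwarzian derivative. By the Koebe principle \cite[Chapter IV.1]{MS}, it has bounded distortion on the preimage of $[0,\e]$. Thus, for fixed $\beta>1/\ell$ and large $n$, we have $\widetilde F(x)\asymp L_nx^\ell$ on $(0,\e^\beta]$. The function $\widetilde B$ of the parameter $t_n$ therefore satisfies
\begin{equation}\label{eq:B}
\widetilde B(x)=\log(1/x)+O(\log L_n)\qquad(0<x\le\e^\beta).
\end{equation}

Choose $\nu$ with $B(y_1)<\nu<\ell B(y_2)$. For each large $j$ choose $n$ so that $L_n\sim\ell^j\nu$. Let $y_i(t)$ denote the continuation of $y_i$ as an iterate of an endpoint of $J$. We claim that, as $j\to\infty$,
\[\ell^{-j}\log\bigl(1/F_t^j(y_i(t))\bigr)\to B(y_i).\]
Indeed, any fixed number of iterates converges as $t\to t_0$. After that, the $j'$th iterate changes the normalized logarithm by $O(\ell^{-j'})$, provided the $\ell$th power of the current point is much larger than $\e$. By induction this holds for all $j'\le j$, because $B(y_i)<\nu$.

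So $F_t^j(y_i(t))=\e^{B(y_i)/\nu+o(1)}$, and both exponents lie in $(1/\ell,1)$. By \eqref{eq:B}, the ratio of the values of $\widetilde B$ at these two points tends to $B(y_1)/B(y_2)<\ell$. Hence $t_n$ captures $J$.
\end{proof}

\begin{proof}[Completion of proof of Theorem \ref{th:circle}]
The parameter $0$ captures a small interval $J\subset(0,1)$. Lemma \ref{lem:capture} gives a convergent sequence of parameters capturing $J$, whose rotation numbers satisfy
\[\frac{p_k}{q_k}-\frac{p_{k+1}}{q_{k+1}}=\frac1{q_kq_{k+1}},\qquad q_{k+1}\ge2q_k.\]
The rotation number $\varrho$ of the limit satisfies $0<p_k/q_k-\varrho\le2/(q_kq_{k+1})$, so it is irrational. Disjointness of the iterates of the open interval $J$ is a closed condition on $t$. So $J$ is wandering for the limit parameter.
\end{proof}

To obtain an interval map, replace $J$ by an iterate such that neither it nor its preimage contains $0$, and cut the circle at a point of $J$. The resulting map has a single jump, which lies in the preimage of $J$. Replace it near the jump by a smooth map with two quadratic turning points. The image of $J$ is still wandering, and the only asymmetric critical point is the inflection point of orders $(1,\ell)$.

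\end{document}
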